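\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm,fullpage,hyperref}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\mb}{\mathbf}
\newcommand{\mc}{\mathcal}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\HH}{\mathcal H}
\newcommand{\RR}{\mathcal R}
\newcommand{\Tm}{T_{\max}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vr}{\varrho}

\begin{document}

\title{On the threshold for blowup for the supercritical quadratic wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the dynamics of the quadratic wave equation in nine space dimensions near the explicit self-similar solution $u^*$ of Csobo, Glogi\'c and Sch\"orkhuber. We assume no symmetry and allow every Sobolev regularity above scaling. The data whose evolution stays close to $u^*$ form a $C^{1,1}$ hypersurface, and they blow up via $u^*$. On one side of this hypersurface, solutions blow up earlier, and their first singularities are all of ODE type. On the other side, solutions remain regular beyond the blowup time of the threshold solution and tend to zero in similarity coordinates. The proof rests on an analysis of both branches of the unstable manifold of $u^*$ far from equilibrium.
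\end{abstract}

\maketitle

\section{Introduction}

We consider real-valued solutions of
\begin{equation}\label{NLW}
\Box u:=(\partial_t^2-\Delta_x)u=u^2,\qquad x\in\R^9.
\end{equation}
The scaling $u\mapsto\lambda^2u(\lambda t,\lambda x)$ preserves $\dot H^{5/2}\times\dot H^{3/2}$, so the equation is energy supercritical. It has the self-similar solutions
\[
u^{\mathrm{ODE}}(t,x)=\frac6{t^2},\qquad u^*(t,x)=\frac{240(7t^2-|x|^2)}{(7t^2+5|x|^2)^2}.
\]
The first one is stable \cite{DS,CGS,O}. The second one was discovered by Csobo, Glogi\'c and Sch\"orkhuber \cite{CGS}. Their main theorem concerns smooth perturbations of the data of $u^*$ that are small in $H^6\times H^5$ on a ball. After a correction by a multiple of one fixed function, such data lead to blowup via a translated and boosted copy of $u^*$ inside a backward light cone.

It is conjectured in \cite{CGS} that $u^*$ is relevant for the threshold dynamics of Eq.~\eqref{NLW}. The theorem there does not describe the uncorrected data, and it leaves open whether the corrected data form a hypersurface in a physical data space. We prove that they do, and we determine the outcome in similarity coordinates on both sides.

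\subsection{Main results}

\subsubsection{Preliminaries}
Throughout, $\frac52<s\le3$, and $\HH=\dot H^s(\R^9)\times\dot H^{s-1}(\R^9)$ has norm $\|\cdot\|$. We write $u[t]=(u(t,\cdot),\partial_tu(t,\cdot))$. Data $u[0]\in\HH$ generate a unique strong solution on a maximal interval $[0,\Tm)$, see Sec.~\ref{Sec:Local}. The rescaling
\[
\RR_{\vr,x_0}\mb f=\big(\vr^2f_1(x_0+\vr\,\cdot),\vr^3f_2(x_0+\vr\,\cdot)\big)
\]
satisfies $\|\RR_{\vr,x_0}\mb f\|=\vr^{s-5/2}\|\mb f\|$. In similarity coordinates with \emph{vertex} $p=(T,x_0)$, the solution $u$ becomes
\[
\Psi_p(\tau)=\RR_{Te^{-\tau},x_0}\,u[T-Te^{-\tau}].
\]
Let $\Lambda_a$ be the Lorentz boost with rapidity $a\in\R^9$, and set
\[
p_*=(1,0),\qquad \mb U_a=(u^*\circ\Lambda_a)[-1],\qquad \bm\kappa_a=(u^{\mathrm{ODE}}\circ\Lambda_a)[-1].
\]
We abbreviate $\mb U=\mb U_0$ and $\bm\kappa=\bm\kappa_0=(6,12)$. The $\mb U_a$ belong to $\HH$, while the $\bm\kappa_a$ are only considered on balls. The correction function of \cite{CGS}, in a convenient normalization, is
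\[
\mb h(\xi)=28224\left(\frac1{(7+5|\xi|^2)^3},\frac{35-5|\xi|^2}{(7+5|\xi|^2)^4}\right).
\]

Given $\eps_0>0$, we call $u$ \emph{confined with vertex $p$} if $|p-p_*|\le\eps_0$ and $\|\Psi_p(\tau)-\mb U\|\le\eps_0$ for all $\tau\ge0$. If $\Tm<\infty$, a point $x_1$ is \emph{regular} if $u[t]$ stays bounded in $H^s\times H^{s-1}$ near $x_1$ as $t\to\Tm$, and \emph{singular} otherwise. It is \emph{of ODE type} if $\Psi_{(\Tm,x_1)}(\tau)$ converges exponentially to some $\bm\kappa_a$ in $H^s\times H^{s-1}$ on the unit ball.

\subsubsection{The threshold theorem}

\begin{theorem}\label{main}
Let $\frac52<s\le3$. There are constants $\delta,\eps_0,\omega,t_->0$ and $t_+\in[0.88,1]$ with the following property. On $\mc B=\{\mb f\in\HH:\|\mb f-\mb U\|<\delta\}$ there are a real function $\beta$ of class $C^{1,1}$ and a Lipschitz map $p=(T,x_0)$ such that
\[
\beta(\mb U)=0,\qquad p(\mb U)=p_*,\qquad D\beta(\mb f)\mb h=1.
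\]
In particular, $\mc M=\{\beta=0\}$ is a $C^{1,1}$ hypersurface. For $\mb f\in\mc B$, the solution $u$ with $u[0]=\mb f$ behaves as follows, where $\beta$ and $p$ are evaluated at $\mb f$.
\begin{enumerate}
\item It is confined if and only if $\beta=0$. In this case $\Tm=T$, and for some $a\in\R^9$,
\begin{equation}\label{Eq:Conv}
|a|+\sup_{\tau\ge0}e^{\omega\tau}\|\Psi_p(\tau)-\mb U_a\|\lesssim\|\mb f-\mb U\|.
\end{equation}
If also $\mb f\in\dot H^k\times\dot H^{k-1}$ for some $k>s$, then $\Psi_p(\tau)-\mb U_a=O(e^{-\omega\tau})$ in that space.
\item If $\beta>0$, then
\[
\Tm=T-(t_++o(1))\beta^{1/3}.
\]
There is at least one singular point. Every singular point is of ODE type and lies within $o(\beta^{1/3})$ of $x_0$. Here $o(1)\to0$ as $\mb f\to\mb U$.
\item If $\beta<0$, then
\[
\Tm>T+t_-|\beta|^{1/3}.
\]
In particular, $\Psi_p$ is global and $\|\Psi_p(\tau)\|=O(e^{-(s-5/2)\tau})$.
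\end{enumerate}
\end{theorem}

\begin{remark}\textit{Comparison with \cite{CGS}.}
A small perturbation in $H^6\times H^5$ on a ball extends to a small perturbation in $\HH$. The corrected data are $\mb f-\beta(\mb f)\mb h\in\mc M$, and $p(\mb f)$ is their blowup point. Hence (1) contains the convergence statement of \cite[Theorem 1.1]{CGS}, now on the whole space and with smallness required only in $\HH$. We do not claim Lipschitz dependence of $a$ at this regularity. Since $|\beta|^{1/3}\gg|\beta|$, parts (2) and (3) are insensitive to the way in which $p$ is extended off $\mc M$ as a Lipschitz map.
\end{remark}

\begin{remark}\textit{Regularity.}
The exponent $\frac52$ cannot be lowered. Let $\chi\in C_c^\infty$ equal one on the ball of radius two, and put $\mb g=\chi(\cdot/\vr)\big((6\vr^{-2},12\vr^{-3})-\mb U\big)$. For $1\le s<\frac52$ we have $\mb g\to0$ in $H^s\times H^{s-1}$ as $\vr\to0$. By Proposition \ref{Prop:Par}(b), all data $\mb U+\mb g+\alpha\mb h$ with $|\alpha|\le1$ blow up before time $2\vr$. The endpoint $s=\frac52$ is not treated here.
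\end{remark}

\begin{remark}\textit{What remains open.}
Part (3) gives decay in similarity coordinates and regularity for some time after $T$. One expects these solutions to be global in physical time as well. We do not prove this. We also use explicit formulas that are particular to dimension nine.
\end{remark}

\subsection{Related results}
Self-similar solutions at the threshold for blowup were observed numerically by Bizo\'n, Chmaj and Tabor \cite{BCT}. For the cubic equation, Glogi\'c and Sch\"orkhuber \cite{GS} found an explicit profile and proved its conditional stability in $d=7$. Numerical evidence that it separates ODE blowup from dispersion is given in \cite{GMS}, and this is stated as a conjecture by Kadar and Li \cite{KL}. For the radial quadratic equation in $d=7$, conditional stability beyond the light cone is proved in \cite{CDGMS}. Kim \cite{Kim} constructed self-similar solutions that are stable with finite co-dimension. These stability theorems do not follow solutions that leave a neighborhood of the profile. In the energy critical case, such a description near the ground state is due to Krieger, Nakanishi and Schlag \cite{KNS}.

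Ostermann \cite{O} proved non-radial stability of the ODE blowup in all dimensions, at integer regularities above $d/2$. Blowup stability at low regularity through Strichartz estimates goes back to Donninger \cite{D}. Since we stay above scaling, the classical estimates on bounded time intervals suffice for us. The use of homogeneous Sobolev spaces on the whole space follows Glogi\'c \cite{G}, and we select parameters by Brouwer's theorem as in \cite{O}.

Our only problem-specific input is the spectral analysis of \cite{CGS}, quoted as Theorem \ref{Th:CGS}. Expanding an unstable manifold in a power series is classical, see \cite{CFL}. The main new ingredients are in Sec.~\ref{Sec:Unstable}: positivity and explicit barriers for the coefficients of this series, and an explicit approximate solution that carries the other branch through the singular time. All numerical inequalities there can be checked by hand.

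\subsection{Notation}
We write $\B_r(x)$ for open balls in $\R^9$, with $\B_r=\B_r(0)$ and $\B=\B_1$. For $k\ge s$, $\|\cdot\|_k$ is the $\dot H^k\times\dot H^{k-1}$ seminorm, and $\HH^k\subset\HH$ carries the norm $\|\cdot\|+\|\cdot\|_k$. The spaces of restrictions to a ball $B$, with the quotient norms, are $\HH(B)$ and $\HH^k(B)$. They coincide with the usual Sobolev spaces. Finally, $u_p^*(t,x)=u^*(t-T,x-x_0)$.

\section{The threshold problem in similarity coordinates}

For every vertex $p$, the function $\Psi_p$ is an orbit of the autonomous local semiflow
\[
\mb F_\tau:\ u[0]\mapsto\RR_{e^{-\tau},0}\,u[1-e^{-\tau}].
\]
The $\mb U_a$ are fixed points, and $\mb h$ is an unstable direction at $\mb U$ with exponent $3$. The first three propositions describe the corresponding invariant curve.

\begin{proposition}\label{Prop:W}
There is an analytic curve $\mb W:(-1,1)\to\HH$ with $\mb W(0)=\mb U$ and $\mb W'(0)=\mb h$ such that
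\[
\RR_{|t|,0}\,u^\pm[t]=\mb W(\pm|t|^{-3}),\qquad t<-1,
\]
defines two solutions $u^\pm$ of Eq.~\eqref{NLW}. Equivalently, $\mb F_\tau\mb W(y)=\mb W(e^{3\tau}y)$.
\end{proposition}

We extend $u^\pm$ to their maximal intervals of existence.

\begin{proposition}\label{Prop:Plus}
The solution $u^+$ has maximal time $-t_+$, where $t_+\in[0.88,1]$. Let $t_1<-t_+$ and $\eps>0$. If $u[t_1]$ is sufficiently close to $u^+[t_1]$ in $\HH$, then the maximal time of $u$ is within $\eps$ of $-t_+$. Moreover, the set of singular points of $u$ is non-empty, is contained in $\B_\eps$, and consists of points of ODE type.
\end{proposition}

\begin{proposition}\label{Prop:Minus}
The solution $u^-$ exists on $(-\infty,t_-]$ for some $t_->0$.
\end{proposition}

The next two statements construct $\mc M$ and show that all other solutions leave along $u^\pm$.

\begin{proposition}\label{Prop:M}
There are $\delta,\eps_0,\omega,\beta,p$ as in Theorem \ref{main} for which part (1) holds. Furthermore, the solution with data $\mb f-\beta(\mb f)\mb h$ is confined with vertex $p(\mb f)$.
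\end{proposition}

\begin{proposition}\label{Prop:Exit}
Fix $t_1<0$ with $|t_1|$ large. For $\mb f\in\mc B\setminus\mc M$ put $\vr=|\beta|^{1/3}$. Then
\[
\RR_{\vr,x_0}\,u[T+\vr t_1]\to u^\pm[t_1]\quad\text{in }\HH
\]
as $\mb f\to\mb U$ with $\pm\beta>0$.
\end{proposition}

\section{The wave evolution at low regularity}\label{Sec:Local}

On an interval $I\ni t_0$ of length at most one, define
\[
\|w\|_{X_k}=\sup_{t\in I}\|w[t]\|_k+\|w\|_{L^2\dot W^{k-1,3}},\qquad
\|w\|_X=\|w\|_{X_s}+\|w\|_{L^qL^6},\qquad \tfrac1q=3-s.
\]
The pairs $(2,3)$ and $(q,6)$ are wave admissible in nine dimensions, at regularity $1$ and $s$ respectively. The Strichartz estimates \cite{KT} therefore give
\[
\|w\|_X\lesssim\|w[t_0]\|+\|\Box w\|_{L^1\dot H^{s-1}},\qquad
\|w\|_{X_k}\lesssim\|w[t_0]\|_k+\|\Box w\|_{L^1\dot H^{k-1}}.
\]
The fractional Leibniz rule \cite{GO} with $\frac12=\frac13+\frac16$, and H\"older's inequality in time, yield
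\begin{equation}\label{Eq:Bilinear}
\|vw\|_{L^1\dot H^{k-1}}\lesssim|I|^{s-5/2}\big(\|v\|_{X_k}\|w\|_X+\|v\|_X\|w\|_{X_k}\big),\qquad k\ge s.
\end{equation}

A \emph{strong solution} is a solution of Duhamel's formula that is continuous in $\HH$ and locally belongs to $X$. Picard iteration based on \eqref{Eq:Bilinear} gives the usual facts. Strong solutions exist and are unique, with a lifespan bounded below in terms of $\|u[t_0]\|$. They depend analytically on the data on compact subintervals of the lifespan. Regularity in $\HH^k$ persists, and the speed of propagation is at most one.

By a solution in a backward light cone we mean a function that agrees there, on short time intervals, with strong solutions. By finite speed of propagation such solutions are unique. Thus $\mb F_\tau$ descends to a local semiflow on $\HH(\B)$ which is analytic in the data and has the fixed points $\bm\kappa_a$.

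\begin{lemma}\label{Le:Mult}
Suppose $|\partial^\alpha V(x)|\lesssim_\alpha\langle x\rangle^{-2-|\alpha|}$ for all $\alpha$. Then multiplication by $V$ is compact from $\dot H^s$ to $\dot H^{s-1}$, and for $k\ge s$,
\[
\|Vw\|_{\dot H^{s-1}}+\|Vw\|_{\dot H^k}\lesssim\|w\|_{\dot H^s}+\|w\|_{\dot H^k}.
\]
\end{lemma}

\begin{proof}
The Sobolev product law gives $\|Vw\|_{\dot H^{s-1}}\lesssim\|V\|_{\dot H^{7/2}}\|w\|_{\dot H^s}$. Approximating $V$ in $\dot H^{7/2}$ by test functions and using Rellich's theorem proves compactness. The Leibniz rule bounds $\|Vw\|_{\dot H^k}$ by $\|V\|_{L^\infty}\|w\|_{\dot H^k}+\|V\|_{\dot W^{k,9/s}}\|w\|_{L^{18/(9-2s)}}$, and Sobolev embedding concludes the proof.
\end{proof}

\section{Linearization around the self-similar solutions}

We use the following result from \cite[Proposition 5.5, Lemma 5.6 and Proposition 8.1]{CGS}, in the numbering of the first arXiv version. For the ODE profile see also \cite{O}.

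\begin{theorem}[\cite{CGS}]\label{Th:CGS}
On $H^5(\B)\times H^4(\B)$, the spectrum in $\{\operatorname{Re}\lambda\ge0\}$ of the generator of the linearized flow at $\mb U$ consists of the semisimple eigenvalues $0$, $1$ and $3$. The eigenspaces $E_0$, $E_1$, $E_3$ have dimensions $9$, $10$, $1$. They are spanned by $\partial_a\mb U_a|_{a=0}$, by $\partial_pu_p^*[0]|_{p=p_*}$, and by $\mb h$, respectively.

At $\bm\kappa$, this part of the spectrum consists of the semisimple eigenvalues $0$ and $1$. The eigenspaces $E_0$ and $E_1$ have dimensions $9$ and $1$, and are spanned by $\partial_a\bm\kappa_a|_{a=0}$ and by $(1,3)$.
\end{theorem}

In the case of $\mb U$, we regard these explicit eigenfunctions as elements of $\HH$. In the case of $\bm\kappa$, we put $E_3=\{0\}$.

\begin{proposition}\label{Prop:Spec}
Let $\mb L=D\mb F_1(\mb U)$ on $\HH$, or $\mb L=D\mb F_1(\bm\kappa)$ on $\HH(\B)$. The space splits into closed invariant subspaces $E_-\oplus E_0\oplus E_1\oplus E_3$. We have $\mb L=e^j$ on $E_j$, and $\mb L$ has spectral radius less than one on $E_-$.
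\end{proposition}

\begin{proof}
The operator $\mb L$ is the rescaled solution map of $\Box w=Vw$ on $[0,1-e^{-1}]$. In the first case $V=2u^*_{p_*}$. In the second, $V=12\chi(x)(1-t)^{-2}$ with a cutoff $\chi$ equal to one on $\B_2$, and we pass to the quotient space.

Write $\mb L=\mb S+\mb K$, with $\mb S$ the free part. Conservation of homogeneous norms and scaling show that $\mb S$ has norm at most $e^{5/2-s}<1$ on each $\HH^k$. By Duhamel's formula and Lemma \ref{Le:Mult}, $\mb K$ is compact on $\HH$ and maps $\HH^k$ to $\HH^{k+1}$. The same holds on the quotient spaces. Hence the spectrum of $\mb L$ in $|\zeta|>e^{5/2-s}$ consists of isolated eigenvalues of finite multiplicity.

Let $E$ be the complexified spectral subspace for $|\zeta|\ge1$. If $(\zeta-\mb L)\mb f=\mb g$, then $\mb f=(\zeta-\mb S)^{-1}(\mb g+\mb K\mb f)$. By induction along Jordan chains, $E$ therefore consists of smooth functions. The linearized flow commutes with $\mb L$, so it acts on $E$ as $e^{\tau M}$, where the eigenvalues of $M$ have non-negative real part. By Theorem \ref{Th:CGS}, restriction to $\B$ maps $E$ into $E_0\oplus E_1\oplus E_3$. Conversely, the listed functions are eigenfunctions of $\mb L$.

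It remains to see that restriction is injective on $E$ in the first case. Otherwise some eigenfunction $\mb f$ of $M$, with eigenvalue $\lambda$, vanishes on $\B$. Each spherical harmonic coefficient of $f_1$ is a smooth solution of a second order ODE on $(0,\infty)$. The only singular point there is the regular singular point $|\xi|=1$. A solution that vanishes to infinite order at such a point is zero. Thus $f_1=0$ and $f_2=(\lambda+2+\xi\cdot\nabla)f_1=0$, a contradiction.
\end{proof}

We fix $\omega\in(0,s-\frac52)$ and an equivalent norm on $E_-$ in which $\|\mb L\|\le e^{-2\omega}$.

Now let $\mb L_a=D\mb F_1(\mb U_a)$ with $a$ small. The function $\mb h$ is the trace at $t=-1$ of $-28224\,t(7t^2+5|x|^2)^{-3}$, which solves the equation linearized at $u^*$. Composition with $\Lambda_a$ gives an eigenfunction $\mb h_a$ of $\mb L_a$ with eigenvalue $e^3$. The derivatives of $u^*\circ\Lambda_a$ give ten independent eigenfunctions with eigenvalue $e$. By continuity of the Riesz projections, these account for the whole spectrum of $\mb L_a$ in $|\zeta|\ge2$.

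Write the Riesz projection for $e^3$ as $\mb f\mapsto\pi_a(\mb f)\mb h_a$. Both $\pi_a$ and $\mb h_a$ are smooth in $a$. On $\ker\pi_a$, the norm $|\mb r|_a=\sup_{n\ge0}e^{-n}\|\mb L_a^n\mb r\|$ is equivalent to $\|\cdot\|$, uniformly in $a$, and
\begin{equation}\label{Eq:La}
|\mb L_a\mb r|_a\le e|\mb r|_a.
\end{equation}
In the \emph{adapted norm} $c\,\mb h_a+\mb r\mapsto\max\{|c|,|\mb r|_a\}$, the operator $\mb L_a$ has norm $e^3$.

\section{The unstable manifold of \texorpdfstring{$u^*$}{u*}}\label{Sec:Unstable}

\subsection{The series and proof of Proposition \ref{Prop:W}}
We look for solutions of the form
\begin{equation}\label{Eq:Series}
u^\pm(t,x)=t^{-2}\,\Phi\big(\pm|t|^{-3},|x|^2/t^2\big),\qquad\Phi(y,z)=\sum_{n\ge0}y^nU_n(z).
\end{equation}
Here $U_0=\frac{48}7(6Z^{-2}-Z^{-1})$ with $Z=1+\frac57z$ is the profile of $u^*$. Eq.~\eqref{NLW} is equivalent to
\begin{equation}\label{Eq:Rec}
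\mc T_{3n}U_n=\sum_{k=1}^{n-1}U_kU_{n-k},\qquad n\ge1,
\end{equation}
where
\[
\mc T_\mu f=4z(z-1)f''+\big((4\mu+14)z-18\big)f'+\big((\mu+2)(\mu+3)-V\big)f,\qquad V=\frac{480(7-z)}{(7+5z)^2}.
\]
We call $f$ \emph{completely monotone} if $(-1)^jf^{(j)}\ge0$ on $[0,1]$ for all $j\ge0$. This class is closed under sums and products. It contains $Z^{-1}$ and $7-z$, hence also $V=2U_0$.

\begin{lemma}\label{Le:MP}
Let $\mu\ge9$.
\begin{enumerate}
\item Let $J=[0,1]$ or $J=[0,\infty)$. If $f$ is smooth and $\mc T_\mu f\ge0$ on $J$, then $f\ge0$ on $J$.
\item If $f$ is smooth and $\mc T_\mu f$ is completely monotone, then so is $f$.
\item If $g$ is holomorphic on $\mathbb C\setminus(-\infty,-\frac75]$, then $\mc T_\mu f=g$ has a unique solution that is holomorphic there.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $f_j=(-1)^jf^{(j)}$ and $g=\mc T_\mu f$, and define $g_j,V_j$ in the same way. Differentiation gives
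\begin{multline*}
4z(z-1)f_j''+\big((4\mu+14+8j)z-18-4j\big)f_j'+\big((\mu+2j+2)(\mu+2j+3)-V\big)f_j\\
=g_j+\sum_{i=1}^j\binom jiV_if_{j-i}.
\end{multline*}
The coefficient of $f_j$ is positive because $V\le480/7$. The coefficient of $f_j'$ is negative at $0$ and positive at $1$. So the left side is negative at a negative minimum of $f_j$ on $[0,1]$, even if it is attained at an endpoint. This proves (1) on $[0,1]$, and (2) follows by induction.

For $z>1$, the function $\varphi=(z-1)^{-(\mu+2)/2}$ satisfies
\[
(z-1)\mc T_\mu\varphi=-\big((\mu+2)(\mu-6)+(z-1)V\big)\varphi<0,
\]
since $(z-1)V>-96/5$. For $\eps>0$ we have $\mc T_\mu(f+\eps)>0$ and $f(1)+\eps>0$. If $f+\eps$ had a zero in $(1,\infty)$, then $(f+\eps)/\varphi$ would have a positive local maximum. There $\mc T_\mu(f+\eps)<0$, which is impossible. This completes the proof of (1).

The Frobenius indices are $\{0,-\frac72\}$ at $0$ and $\{0,2-\mu\}$ at $1$. Hence near either point there is a holomorphic solution of $\mc T_\mu f=g$, unique up to a multiple of the regular homogeneous solution. By (1), the two regular homogeneous solutions are linearly independent. So we can match in exactly one way to get a solution holomorphic near $[0,1]$. It continues to the slit plane, which contains no further singular point.
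\end{proof}

Define
\[
e_n=\tfrac{288}7(n+1)Z^{-n-2},\qquad S_n=\sum_{k=1}^{n-1}e_ke_{n-k}=\tfrac16\big(\tfrac{288}7\big)^2(n^2-1)(n+6)Z^{-n-4}.
\]
From the identity
\begin{multline*}
\mc T_\mu Z^{-k}=(2k-\mu-2)(2k-\mu-3)Z^{-k}\\
+\tfrac17\big(k(28\mu+112-76k)+96\big)Z^{-k-1}+\tfrac{48}7(k+4)(k-3)Z^{-k-2}
\end{multline*}
we obtain
\begin{equation}\label{Eq:en}
\mc T_{3n}e_n=\Big(1+\frac{n-2}{n+6}\cdot\frac{Z(7Z+8)}{48}\Big)S_n.
\end{equation}
Thus $U_1=e_1$ and $U_2=e_2$ solve \eqref{Eq:Rec}. For $n\ge3$ we define $U_n$ by Lemma \ref{Le:MP}(3).

\begin{lemma}\label{Le:Barrier}
For $n\ge1$, both $U_n$ and $e_n-U_n$ are completely monotone, and $0\le U_n\le e_n$ on $[0,\infty)$. For $n\ge2$ we have $U_n\ge\frac{12}7(\frac7{10})^ne_n$ on $[0,1]$.
\end{lemma}

\begin{proof}
By \eqref{Eq:Rec} and \eqref{Eq:en}, $\mc T_{3n}(e_n-U_n)$ is a non-negative combination of $Z^{-n-2}$, $Z^{-n-3}$, $(e_k-U_k)e_{n-k}$ and $U_k(e_{n-k}-U_{n-k})$. The first two claims follow by induction from Lemma \ref{Le:MP}.

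Put $\theta=\frac{12}7$ and $q=\frac7{10}$. Then $U_1=\frac56\theta qe_1$ and $U_2\ge\theta q^2e_2$. For $n\ge3$, the induction hypothesis gives
\[
\mc T_{3n}U_n\ge\theta^2q^n\big(S_n-\tfrac13e_1e_{n-1}\big)=\theta^2q^n\Big(1-\frac{4n}{(n^2-1)(n+6)}\Big)S_n.
\]
On $[0,1]$ we have $Z(7Z+8)/48\le\frac57$, so $\mc T_{3n}e_n\le\big(\theta-\frac{40}{7(n+6)}\big)S_n$. Since $6n\le5(n^2-1)$, it follows that $\mc T_{3n}(U_n-\theta q^ne_n)\ge0$. Now apply Lemma \ref{Le:MP}(1).
\end{proof}

By Lemma \ref{Le:Barrier}, the radius of convergence $y_+$ of $\Phi(\cdot,0)$ lies in $[1,\frac{10}7]$. We set $t_+=y_+^{-1/3}\in[0.88,1]$. Moreover,
\[
\Phi(y,z)=\sum_{n,k\ge0}\gamma_{nk}\,y^n(1-z)^k,\qquad\gamma_{nk}\ge0.
\]
Let $\Omega$ be the set of $(y,w)\in(0,\infty)^2$ with $\sum\gamma_{nk}y^nw^k<\infty$. It contains $(y,1)$ for all $y<y_+$. Comparison with $e_n$ shows that it contains all points with $y<1+\frac57(1-w)$, in particular $(\frac12,\frac32)$ and $(\frac32,\frac15)$. By H\"older's inequality, $\Omega$ is logarithmically convex. Consequently,
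\begin{align}
&(y,w)\in\Omega\quad\text{if }1\le w\le\tfrac32\text{ and }y<y_+w^{-3},\label{Eq:Om1}\\
&\text{for each }w<1\text{ there is }y>y_+\text{ with }(y,w)\in\Omega.\label{Eq:Om2}
\end{align}

For $z\ge\frac32$, in the variable $\log z$, Eq.~\eqref{Eq:Rec} is a non-degenerate second order ODE. Its coefficients and their derivatives are $O(n^2)$. Starting from $0\le U_n\le e_n$, interpolation on unit intervals and induction on $j$ give
\begin{equation}\label{Eq:Ext}
|(z\partial_z)^jU_n(z)|\le C_jn^{C_j}Z^{-n-2},\qquad z\ge\tfrac32,\quad n\ge1.
\end{equation}
In this region $Z>2>y_+$.

\begin{proof}[Proof of Proposition \ref{Prop:W}]
Set
\[
\mb W(y)=\sum_{n\ge0}y^n\big(U_n(|\xi|^2),(3n+2+\xi\cdot\nabla)U_n(|\xi|^2)\big).
\]
The terms $n=0,1$ are $\mb U$ and $y\mb h$. By \eqref{Eq:Om1} and \eqref{Eq:Ext}, the series $\mb W(y)-\mb U$ converges for $|y|<y_+$ in $H^k\times H^k$, for every $k$. So \eqref{Eq:Series} defines strong solutions on $(-\infty,-t_+)$.
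\end{proof}

\subsection{ODE blowup of \texorpdfstring{$u^+$}{u+}}

\begin{lemma}\label{Le:ODE}
As $\theta\to0^+$, we have $\RR_{\theta,0}\,u^+[-t_+-\theta]\to\bm\kappa$ in $C^\infty_{\mathrm{loc}}(\R^9)$. If $\chi\in C_c^\infty$ equals one near the origin, then $(1-\chi)u^+[t]$ stays bounded in $\HH$ as $t\uparrow-t_+$.
\end{lemma}

\begin{proof}
The second claim follows from \eqref{Eq:Om2} and \eqref{Eq:Ext}. For the first, put $v(\vr,\sigma)=\vr^{-2}\Phi(\vr^{-3},\sigma/\vr^2)$, so that $u^+=v(-t,|x|^2)$. Let $f(\theta)=v(t_++\theta,0)$, which is a decreasing function.

\emph{Step 1: $f(\theta)\to\infty$ as $\theta\to0$.} We evaluate \eqref{Eq:Rec} at $z=0$ and use $U_n'(0)\le0$. For $n\ge2$ we have $(3n+2)(3n+3)-V(0)\ge n$, and hence
\[
nU_n(0)\le\sum_{k=1}^{n-1}U_k(0)U_{n-k}(0).
\]
The partial sums $Q_N(y)=\sum_{n=1}^Ny^nU_n(0)$ thus satisfy $yQ_N'\le yU_1(0)+Q_N^2$. If they were bounded at $y_+$, ODE comparison would bound them slightly beyond $y_+$, uniformly in $N$. This contradicts the definition of $y_+$.

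\emph{Step 2: an upper bound.} By \eqref{Eq:Om1}, the double series for $v(t_++\theta,\sigma)$ converges absolutely for $|\sigma|<\theta/2$ and $\theta$ small. The function $\tilde v(\theta,X)=v(t_++\theta,-|X|^2)$, with $X\in\R^9$, solves the \emph{elliptic} equation
\[
(\partial_\theta^2+\Delta_X)\tilde v=\tilde v^2\qquad\text{for }|X|^2<\theta/2.
\]
The Keller--Osserman bound \cite{Ke,Os} states that a solution of this equation on a ball of radius $R$ is at most $CR^{-2}$ at the center. If $|X|^2\le\theta/8$ and $\theta$ is small, we may take $R=\theta/4$. So $\tilde v\lesssim\theta^{-2}$ at such points. Since $\gamma_{nk}\ge0$, the bound extends to complex arguments:
\begin{equation}\label{Eq:KO}
|v(\vr,\sigma)|\lesssim\theta^{-2}\qquad\text{for }|\vr-t_+-\theta|\le\theta/2,\quad|\sigma|\le\theta/16.
\end{equation}

\emph{Step 3: asymptotics.} Eq.~\eqref{NLW} at $x=0$ reads $f''=f^2+18\,\partial_\sigma v(t_++\theta,0)$. The last term is non-positive, and it is $O(\theta^{-3})$ by \eqref{Eq:KO} and Cauchy's estimate. Integrating $f''\le f^2$ gives $f'^2\le\frac23f^3+C$. With Step 1, this implies $f\ge(6-o(1))\theta^{-2}$. Therefore $f''=(1+O(\theta))f^2$, and two integrations give $\theta^2f\to6$.

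By \eqref{Eq:KO}, the holomorphic functions $(\lambda,\sigma)\mapsto\theta^2v(t_++\theta\lambda,\theta^2\sigma)$ are uniformly bounded for $|\lambda-1|<\frac12$ and $|\sigma|<1/(16\theta)$. Every limit as $\theta\to0$ is thus independent of $\sigma$, and hence equals $6\lambda^{-2}$. This proves the claim.
\end{proof}

\subsection{Proof of Proposition \ref{Prop:Minus}}
The series \eqref{Eq:Series} represents $u^-$ only for $t<-t_+$. To go further we construct an approximate solution and estimate the error in the Wiener algebra $\mc A$ of functions with integrable Fourier transform. We normalize its norm so that the Gaussians $e^{-\alpha|x|^2}$ have norm one. The norm is then submultiplicative and invariant under dilations, and it dominates the supremum norm.

Put $\vr=-t$ and $b=\frac{48}7$. For a positive function $G=G(\vr)$ define
\[
\tilde u=b\Big(\frac P{Y^2}-\frac1Y\Big),\qquad P=7\vr^2-G,\qquad Y=G+\tfrac57|x|^2.
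\]
The choice $G=\vr^2$ gives $u^*$. In general, direct differentiation shows that
\[
\Box\tilde u-\tilde u^2=b\,(J_3Y^{-3}+J_4Y^{-4}),
\]
where
\[
J_3=2G'^2-56\vr G'-2PG''+156\vr^2-28G,\qquad J_4=6P(G'^2+4G-8\vr^2).
\]
Since $(k-1)!\,Y^{-k}=\int_0^\infty\alpha^{k-1}e^{-\alpha Y}d\alpha$, we have
\[
\|\tilde u\|_{\mc A}\le N:=\frac bG\,\nu\Big(\frac PG\Big),\qquad
\|\Box\tilde u-\tilde u^2\|_{\mc A}\le E:=b\Big(\frac{|J_3|}{G^3}+\frac{|J_4|}{G^4}\Big).
\]
Here $\nu(r)=\int_0^\infty|r\alpha-1|e^{-\alpha}d\alpha$. This function is convex and equals $1-r$ for $r\le0$. For $r>0$,
\[
\nu(r)=r-1+2\int_0^{1/r}(1-r\alpha)e^{-\alpha}d\alpha\le r-1+\frac1r.
\]

We now set $y=\frac43\vr^{-3}$, $g=1+y+\frac1{12}y^2$ and $m=y/(1+y)$, and choose
\[
G=\begin{cases}\vr^2g,&\vr\ge1,\\ \frac{67}{27},&0\le\vr<1,\end{cases}
\qquad
R=\begin{cases}\frac92\vr^{-2}m^3,&\vr\ge1,\\ 6(\vr+\frac1{50})^{-2}-6+\frac65\vr^5,&0\le\vr<1.\end{cases}
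\]
The function $G$ is continuous, and $G'(1^+)=\frac2{27}$. Since $\partial_G\tilde u=-2bPY^{-3}$, the jump of $\partial_t\tilde u$ at $\vr=1$ has $\mc A$-norm at most
\[
2b\cdot\tfrac{122}{27}\cdot\tfrac2{27}\cdot\big(\tfrac{27}{67}\big)^3<0.31.
\]

\begin{lemma}\label{Le:Super}
For all $\vr\ge0$,
\[
R(\vr)\ge0.31(1-\vr)_++\int_\vr^\infty(\vr'-\vr)\big(2NR+R^2+E\big)(\vr')\,d\vr'.
\]
\end{lemma}

\begin{proof}
At $\vr=1$ we have
\[
R(1^+)=\tfrac{288}{343}<0.96<R(1^-),\qquad -R'(1^+)=\tfrac{41}7\cdot\tfrac{288}{343}<4.92,\qquad -R'(1^-)>5.3.
\]
It therefore suffices to prove $R''\ge2NR+R^2+E$ on each of the two intervals.

\emph{The case $\vr>1$.} Here $m\le\frac47$. From $G'=\vr(2-y-\frac13y^2)$ and $G''=2+2y+\frac53y^2$ we find
\[
J_3=\vr^2y^3\big(5+\tfrac12y\big),\qquad J_4=\vr^4y^3(7-g)\big(4+\tfrac23y\big).
\]
Since $1/g\le1-m$, we have $y/g\le m$ and $1<P/G\le6-7m$. Consequently,
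\[
\vr^4E\le bm^3\Big(5+\tfrac12y+(6-7m)\big(4+\tfrac23y\big)\Big)\le bm^3\big(29-\tfrac{70}3m\big)=m^3\big(\tfrac{1392}7-160m\big).
\]
By convexity, $(6-7m)^{-1}\le\frac16+\frac7{12}m$. The bound on $\nu$ then gives
\begin{equation}\label{Eq:N}
2\vr^2N\le(1-m)\big(\tfrac{496}7-88m\big).
\end{equation}
Finally, $\vr^4R''=\frac92m^3(132-234m+108m^2)$. Altogether,
\[
\vr^4m^{-3}(R''-2NR-R^2-E)\ge\tfrac{534}7-\tfrac{1247}7m+90m^2-\tfrac{81}4m^3.
\]
The right side decreases on $[0,\frac47]$ and equals $\frac{34}{343}>0$ at $m=\frac47$.

\emph{The case $\vr<1$.} Put $C=6-\frac65\vr^5$ and $\zeta=\vr^2/G\le0.403\vr^2$. Then $R''=(R+C)^2+24\vr^3$, and $C^2+24\vr^3\ge36+11\vr^3$. Hence
\begin{equation}\label{Eq:Late}
R''-2NR-R^2\ge36+11\vr^3+2(C-N)R.
\end{equation}
The function $R$ is decreasing, so $R>0.96$ throughout and $R>28$ for $\vr\le0.4$. Also $N\le2.764\,\nu(7\zeta-1)$.

If $7\zeta\ge1$, convexity gives $\nu\le\max\{\nu(0),\nu(\frac{122}{67})\}\le1.371$. Then $N\le3.8$, while $C\ge4.8$. If $7\zeta\le1$, then $\vr<0.6$, $C>5.9$ and $N\le2.764(2-7\zeta)$. It follows that $C-N\ge1$ on $[0.4,1]$. On $[0,0.4]$ we have $C>5.98$ and $N<5.53$, so $C-N\ge0.45$. Thus the right side of \eqref{Eq:Late} is at least
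\[
61\quad\text{on }[0,0.4],\qquad 37.9+11\vr^3\quad\text{on }[0.4,1].
\]

On the other hand, $G'=0$ gives
\[
E\le1.114\,H(\zeta),\qquad H(\zeta)=|156\zeta-28|+24|7\zeta-1|(1-2\zeta).
\]
On $[0,\frac17]$ the function $H$ decreases from $52$, so $E\le58$ for $\vr\le0.4$. If $\vr\ge0.4$ and $\zeta\le\frac7{39}$, then $H<30$ and $E<34$. If $\zeta\ge\frac7{39}$, then
\[
H=1.76+103.2\zeta-336(\zeta-0.4)^2,\qquad\text{so}\qquad E\le2+46.4\vr^2\le37.9+11\vr^3.
\]
This proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:Minus}]
After a rescaling of $u^-$, which does not affect the claim, we have $\RR_{\vr,0}u^-[-\vr]=\mb W(-y)$ for large $\vr$. Expansion in $y$ gives
\[
\vr^2\tilde u=U_0-ye_1+y^2e_2+O(y^3),
\]
evaluated at $z=|x|^2/\vr^2$. This agrees with $\Phi(-y,z)$ up to second order. Hence $w=u^--\tilde u$ satisfies $\RR_{\vr,0}w[-\vr]=O(y^3)$ in $H^6\times H^5\subset\mc A\times\mc A$. In particular,
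\[
\|w\|_{\mc A}=O(\vr^{-11}),\qquad\|\partial_tw\|_{\mc A}=O(\vr^{-12}).
\]

We continue $w$ in $H^6\times H^5$ as a solution of
\[
\Box w=2\tilde uw+w^2-(\Box\tilde u-\tilde u^2),
\]
with the jump in $\partial_tw$ at $\vr=1$ that compensates the jump in $\partial_t\tilde u$. The last term belongs to every $H^k$. By energy and Moser estimates, $w$ can be continued in $\vr\ge0$ as long as it stays bounded. By uniqueness, $\tilde u+w=u^-$.

The Fourier multipliers $\cos(t|\nabla|)$ and $\sin(t|\nabla|)/|\nabla|$ have norm at most $1$ and $|t|$ on $\mc A$. Duhamel's formula from $t=-\infty$ therefore gives, for $\phi(\vr)=\|w(-\vr)\|_{\mc A}$,
\[
\phi(\vr)\le0.31(1-\vr)_++\int_\vr^\infty(\vr'-\vr)\big(2N\phi+\phi^2+E\big)d\vr'.
\]
By Lemma \ref{Le:Super}, the function $\psi=(\phi-R)_+$ satisfies
\[
\psi(\vr)\le\int_\vr^\infty(\vr'-\vr)(2N+\phi+R)\psi\,d\vr'.
\]
For large $\vr$, \eqref{Eq:N} shows $2N+\phi+R\le72\vr^{-2}$. So the finite quantity $\sup\vr^{11}\psi$, taken over large $\vr$, is at most $\frac{72}{132}$ times itself, and it vanishes. Gronwall's inequality gives $\psi=0$ on the rest of the interval of existence in $\vr\ge0$.

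Thus $\|w\|_{L^\infty}\le R$, and $R$ is bounded on $[0,\infty)$. Hence $u^-$ exists up to and including $t=0$. By local existence, it extends to some positive time.
\end{proof}

\section{Nonlinear theory}

\subsection{Suppressing the unstable directions}
Let $\Psi_a^*$ stand for $\mb U_a\in\HH$ or for $\bm\kappa_a\in\HH(\B)$, and let $\Psi^*=\Psi^*_0$. We denote by $\mb P_-$, $\mb P_0$, $\mb P_u$ the projections onto $E_-$, $E_0$, $E_u=E_1\oplus E_3$, and put $\mb P_c=\mb P_-+\mb P_0$.

\begin{lemma}\label{Le:Graph}
There is a Lipschitz map $\mb g:E_-\oplus E_0\to E_u$ with $\mb g(0)=0$ and the following property. If $\varphi$ is small and $\mb P_u\varphi=\mb g(\mb P_c\varphi)$, then the orbit of $\Psi^*+\varphi$ is global, and for some $a$,
\[
|a|+\sup_{\tau\ge0}e^{\omega\tau}\|\mb F_\tau(\Psi^*+\varphi)-\Psi_a^*\|\lesssim\|\varphi\|.
\]
\end{lemma}

\begin{proof}
We use the maximum of the norms of the components. Restrict $\mb N(\varphi)=\mb F_1(\Psi^*+\varphi)-\Psi^*-\mb L\varphi$ to a ball of small radius $\delta_1$, and extend it by radial retraction. Its Lipschitz constant is then $O(\delta_1)$. The orbits of $\mb L+\mb N$ with $\sup_ne^{-n/2}\|\varphi_n\|<\infty$ are the solutions of the Lyapunov--Perron equation
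\[
\varphi_n=\mb L^n\mb P_c\varphi_0+\sum_{j<n}\mb L^{n-1-j}\mb P_c\mb N(\varphi_j)-\sum_{j\ge n}(\mb L|_{E_u})^{n-1-j}\mb P_u\mb N(\varphi_j).
\]
For given $\mb P_c\varphi_0$, the right side is a contraction in this weighted norm. So the initial points of these orbits form the graph of a map $\mb g$ with Lipschitz constant $O(\delta_1)$. The graph is forward invariant and contains the fixed points $\Psi_a^*-\Psi^*$ for small $a$.

Let $\varphi_0$ lie on the graph. As long as $\|\varphi_n\|\ll\delta_1$, the inverse function theorem lets us write $\Psi^*+\varphi_n=\Psi^*_{a_n}+\psi_n$ with $\mb P_0\psi_n=0$. The graph property gives $\|\mb P_u\psi_n\|\lesssim\delta_1\|\psi_n\|$, so $\|\psi_n\|=\|\mb P_-\psi_n\|$. Furthermore,
\[
\Psi^*+\varphi_{n+1}-\Psi^*_{a_n}=\mb L\psi_n+O(\delta_1\|\psi_n\|).
\]
Applying $\mb P_0$ and then $\mb P_-$, we get $|a_{n+1}-a_n|\lesssim\delta_1\|\psi_n\|$ and $\|\psi_{n+1}\|\le e^{-\omega}\|\psi_n\|$. For small $\varphi_0$, the orbit therefore never reaches the region where $\mb N$ was modified, and it converges as claimed. Non-integer times are covered by Lipschitz continuity of $\mb F_\tau$ for $0\le\tau\le1$.
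\end{proof}

\subsection{Choice of the blowup parameters}
By Theorem \ref{Th:CGS} there is an isomorphism $\mb G:\R^{10}\to E_1$ with
\begin{equation}\label{Eq:G}
u^*_{p_*+q}[0]=\mb U+\mb Gq+O(|q|^2)\quad\text{in }\HH.
\end{equation}

\begin{proposition}\label{Prop:Par}
{\rm(a)} If $\|\mb f-\mb U\|$ is small, there are $p,\beta$ with $|p-p_*|+|\beta|\lesssim\|\mb f-\mb U\|$ such that the solution with data $\mb f-\beta\mb h$ satisfies \eqref{Eq:Conv}.

{\rm(b)} There is $\delta_2>0$ such that for $\|\mb f-\bm\kappa\|_{\HH(\B_2)}\le\delta_2$ there exists $T\in[\frac12,\frac32]$ with the following property. The solution with data $\mb f$ exists in the backward light cone of $(T,0)$, and $\Psi_{(T,0)}$ converges exponentially in $\HH(\B)$ to some $\bm\kappa_a$.
\end{proposition}

\begin{proof}
In (a), put $\zeta=(p-p_*,\beta)\in\R^{11}$. By \eqref{Eq:G},
\[
\varphi:=\RR_{T,x_0}(\mb f-\beta\mb h)-\mb U=-\mb G(p-p_*)-\beta\mb h+\mb e(\zeta).
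\]
Here $\mb e$ is continuous and $\|\mb e(\zeta)\|\lesssim\|\mb f-\mb U\|+|\zeta|^2$. The condition of Lemma \ref{Le:Graph} becomes
\[
\mb G(p-p_*)+\beta\mb h=\mb P_u\mb e(\zeta)-\mb g(\mb P_c\mb e(\zeta)).
\]
The left side is an isomorphism onto $E_u$. Brouwer's theorem provides a solution in a ball of radius $C\|\mb f-\mb U\|$. Part (b) is proved in the same way, using $\RR_{T,0}\bm\kappa=\bm\kappa+12(T-1)(1,3)+O((T-1)^2)$.
\end{proof}

In both cases the vertex is singular. Indeed, if $u[t]$ stayed bounded near it, the rescaled solution would be $O(e^{-(s-5/2)\tau})$ on $\B$. In particular, $\Tm=T$ in (a).

\subsection{Proof of Proposition \ref{Prop:Plus}}
By Lemma \ref{Le:ODE}, the maximal time of $u^+$ is $-t_+$. We translate time so that it is zero. Using Lemma \ref{Le:ODE}, fix $\theta<\eps$ so small that $\RR_{\theta,x_1}u^+[-\theta]$ is within $\delta_2/2$ of $\bm\kappa$ in $\HH(\B_2)$ for all $|x_1|\le\theta$.

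Let $\chi\in C_c^\infty(\B_{\theta/2})$ equal one near the origin. The data $(1-\chi)u^+[t]$, $-\theta\le t<0$, are bounded in $\HH$. So all data within distance one of them have lifespan at least some $\theta_0>0$. Fix $\theta'<\min\{\theta,\theta_0\}/8$ such that $\RR_{\theta',0}u^+[-\theta']$ is also within $\delta_2/2$ of $\bm\kappa$.

Let $u[t_1]$ be close to $u^+[t_1]$. Then $u$ exists and is close to $u^+$ up to time $-\theta'$. Proposition \ref{Prop:Par}(b) at scale $\theta'$ gives $-\theta'<\Tm\le\theta'$. The solution with data $(1-\chi)u[-\theta']$ exists beyond $\Tm$, and it agrees with $u$ for $|x|\ge\frac78\theta$. Hence $u[t]$ remains bounded in this exterior region.

For $|x_1|\le\theta$, Proposition \ref{Prop:Par}(b) at scale $\theta$ gives a solution in the backward cone of a singular vertex $(T(x_1),x_1)$. It agrees with $u$ before $\Tm$, so $T(x_1)\ge\Tm$. If equality holds, then $x_1$ is of ODE type. Otherwise $(\Tm,x_1)$ is interior to the cone, and $x_1$ is regular.

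If all these points were regular, compactness and a partition of unity would bound $\|u[t]\|$ up to $\Tm$. This contradicts maximality. \qed

\subsection{Comparison with a converging orbit}
Let $\|\mb f-\mb U\|<\delta$, and take $p,\beta,a$ from Proposition \ref{Prop:Par}(a). Put $\mb f_0=\mb f-\beta\mb h$, and let $\Psi_n=\Psi_p(n)$ be the orbit of these data. Then $\mb A_n=D\mb F_1(\Psi_n)$ satisfies $\|\mb A_n-\mb L_a\|\lesssim\delta e^{-\omega n}$.

In the adapted norm, $\|e^{-3}\mb A_n\|\le1+C\delta e^{-\omega n}$. So all products of these operators are uniformly bounded. Since $\pi_a\mb L_a=e^3\pi_a$, the limits
\[
\ell_n=\lim_{j\to\infty}e^{-3(j-n)}\pi_a\mb A_{j-1}\cdots\mb A_n
\]
exist, and
\[
\ell_{n+1}\mb A_n=e^3\ell_n,\qquad\|\ell_n-\pi_a\|\lesssim\delta e^{-\omega n}.
\]
The functional $\ell=\ell_0\circ\RR_{T,x_0}$ satisfies $\|\ell\|\lesssim1$ and $\ell(\mb h)=1+O(\delta)$.

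Let $\mb f'$ be other data, with solution $u'$, and let $\Psi_n'$ be their orbit \emph{with the same vertex $p$}. Set
\[
\mb D_n=\Psi_n'-\Psi_n,\qquad c_n=\ell_n(\mb D_n),\qquad r_n=|\mb D_n-\pi_a(\mb D_n)\mb h_a|_a.
\]
Then $\|\mb D_n\|\simeq|c_n|+r_n$. As long as $\mb D_n$ is small, Taylor's formula and \eqref{Eq:La} give
\begin{equation}\label{Eq:System}
c_{n+1}=e^3c_n+O(\|\mb D_n\|^2),\qquad r_{n+1}\le er_n+C\big(\delta e^{-\omega n}+\|\mb D_n\|\big)\|\mb D_n\|.
\end{equation}

\begin{lemma}\label{Le:Compare}
Let $\eps_0$ be small and $\delta\ll\eps_0$. If $\|\mb f'-\mb U\|\lesssim\delta$ and $u'$ is confined with vertex $p'$, then
\[
|p'-p|\lesssim\|\mb f'-\mb f_0\|,\qquad|\ell(\mb f'-\mb f_0)|\lesssim\|\mb f'-\mb f_0\|^2.
\]
\end{lemma}

\begin{proof}
Fix a small $\eta>0$ and let $\eps_0\le\eta^2$. Put $q_n=e^n(p'-p)/T$, and let $n_*\le\infty$ be the last index with $|q_n|\le\eta$. For $n\le n_*$, the scales associated with the two vertices at time $T-Te^{-n}$ are comparable. Confinement of $u'$ gives $\Psi_n'=u^*_{p_*+q_n}[0]+O(\eps_0)$. By \eqref{Eq:G},
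\[
\mb D_n=\mb Gq_n+O(\eta^2).
\]
Since $\pi_0\mb G=0$, a finite $n_*$ implies
\begin{equation}\label{Eq:End}
|c_{n_*}|\lesssim\eta^2,\qquad r_{n_*}\gtrsim\eta.
\end{equation}

Suppose $|c_n|>r_n$ for some $n\le n_*$. By \eqref{Eq:System}, this inequality persists up to $n_*$, and $|c_n|$ grows by a factor at least $e^2$ in each step. This contradicts \eqref{Eq:End} if $n_*<\infty$, and the boundedness of $\mb D_n$ otherwise. Hence $|c_n|\le r_n$ for all $n\le n_*$, and so
\[
r_{n+1}\le\big(e+C\delta e^{-\omega n}+Cr_n\big)r_n.
\]

Put $\eps=\|\mb f'-\mb f_0\|$. If $\eps=0$, then \eqref{Eq:End} forces $n_*=\infty$, that is, $p'=p$. Let $\eps>0$. By induction, $\|\mb D_n\|\lesssim e^n\eps$ as long as $n\le n_*$ and $e^n\eps\le\eta_1$, where $\eta_1\ll\eta$ is a fixed constant. Let $n_1$ be the last index with $e^n\eps\le\eta_1$, which exists for small $\delta$. By \eqref{Eq:End} we have $n_1<n_*$. Therefore $|p'-p|\lesssim e^{-n_1}\simeq\eps$. Finally, summing the first relation in \eqref{Eq:System},
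\[
|\ell(\mb f'-\mb f_0)|=|c_0|\lesssim e^{-3n_1}|c_{n_1}|+\sum_{n<n_1}e^{-3n}(e^n\eps)^2\lesssim\eps^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:M}]
For $\delta\ll\eps_0$, the solutions from Proposition \ref{Prop:Par}(a) are confined. Let $\tilde{\mb f}\in\mc B$, and suppose that $\mb f'=\tilde{\mb f}-\tilde\beta\mb h$, with $|\tilde\beta|\lesssim\delta$, generates a confined solution with vertex $\tilde p$. Lemma \ref{Le:Compare} gives
\[
\big|\ell(\tilde{\mb f}-\mb f)-(\tilde\beta-\beta)\ell(\mb h)\big|\lesssim\|\tilde{\mb f}-\mb f\|^2+|\tilde\beta-\beta|^2.
\]
Absorbing the last term, we obtain
\[
|\tilde\beta-\beta|+|\tilde p-p|\lesssim\|\tilde{\mb f}-\mb f\|,\qquad
\Big|\tilde\beta-\beta-\frac{\ell(\tilde{\mb f}-\mb f)}{\ell(\mb h)}\Big|\lesssim\|\tilde{\mb f}-\mb f\|^2.
\]
Taking $\tilde{\mb f}=\mb f$ shows that $\beta$ and $p$ are uniquely determined by $\mb f$, and that $u$ is confined if and only if $\beta=0$. The estimates then say that $\beta$ and $p$ are Lipschitz, and that $D\beta=\ell/\ell(\mb h)$. Testing the uniform quadratic estimate with increments of length $\|\tilde{\mb f}-\mb f\|$ shows that $D\beta$ is Lipschitz on a smaller ball. We decrease $\delta$ accordingly.

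It remains to treat higher regularity. Let $\mb f\in\mc M\cap\HH^k$, $\varphi_n=\Psi_p(n)-\mb U_a$ and $k'=\max\{s,k-1\}$. On each unit step, the perturbation solves $\Box w=Vw+w^2$ with $V$ as in Lemma \ref{Le:Mult}. That lemma, \eqref{Eq:Bilinear} and scaling give, for large $n$,
\[
\|\varphi_{n+1}\|_k\le\big(e^{5/2-k}+C\|\varphi_n\|\big)\|\varphi_n\|_k+C\big(\|\varphi_n\|+\|\varphi_n\|_{k'}\big).
\]
Since $\omega<k-\frac52$, induction on $k$ yields $\|\varphi_n\|_k=O(e^{-\omega n})$. The local theory extends this to non-integer times.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:Exit}]
We apply \eqref{Eq:System} with $\mb f'=\mb f$. Then $\mb D_0=\beta\RR_{T,x_0}\mb h=\beta(\mb h+O(\delta))$. Hence $c_0=\beta(1+O(\delta))$ and $r_0\lesssim\delta|c_0|$.

Let $\eta>0$ be arbitrarily small, and let $\delta\le\eta^2$. Until $|c_n|$ first reaches $\eta$, at an index $n_*$, induction in \eqref{Eq:System} gives
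\[
r_n\le C_1(\delta+|c_n|)|c_n|,\qquad c_{n+1}=e^3c_n\big(1+O(|c_n|)\big),
\]
for a sufficiently large fixed $C_1$. Since $|c_n|$ grows geometrically, $c_{n_*}=\beta e^{3n_*}(1+O(\eta))$. With $y_n=\beta e^{3n}$, it follows that
\[
\Psi'_{n_*}=\mb U+y_{n_*}\mb h+O(\eta^2)=\mb W(y_{n_*})+O(\eta^2).
\]

For $n\ge n_*$, let $d_n$ be the distance between $\Psi'_n$ and $\mb W(y_n)$ in the adapted norm for $a=0$. As long as $y_n$ and $d_n$ are small, Proposition \ref{Prop:W} gives
\[
d_{n+1}\le\big(e^3+C|y_n|+Cd_n\big)d_n.
\]
By induction, $d_n\lesssim e^{3(n-n_*)}\eta^2\lesssim\eta|y_n|$ while $|y_n|\le2|t_1|^{-3}$. Define $\tau$ by $Te^{-\tau}=\vr|t_1|$. After one more step of length less than one, we find
\[
\RR_{\vr|t_1|,x_0}\,u[T+\vr t_1]=\Psi_p(\tau)=\mb W(\pm T^3|t_1|^{-3})+O(\eta).
\]
Since $T=1+O(\delta)$ and $\eta$ is arbitrary, the claim follows.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
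Part (1) and the properties of $\beta$ and $p$ are contained in Proposition \ref{Prop:M}. For $\beta\ne0$, consider the rescaled solution
\[
u_\vr(t,x)=\vr^2u(T+\vr t,x_0+\vr x),\qquad\vr=|\beta|^{1/3}.
\]
By Proposition \ref{Prop:Exit}, $u_\vr[t_1]\to u^\pm[t_1]$ as $\mb f\to\mb U$ with $\pm\beta>0$.

If $\beta>0$, we apply Proposition \ref{Prop:Plus} to $u_\vr$ and undo the scaling. This gives (2).

If $\beta<0$, Proposition \ref{Prop:Minus} and continuous dependence show that $u_\vr$ exists on $[t_1,t_-]$, provided $\delta$ is small. Hence $\Tm>T+t_-|\beta|^{1/3}$. Then $u[t]$ is bounded on $[0,T]$, and the decay of $\Psi_p$ follows from the scaling of the norm. \qed

\begin{thebibliography}{99}
\bibitem{BCT} P.~Bizo\'n, T.~Chmaj, Z.~Tabor, \emph{On blowup for semilinear wave equations with a focusing nonlinearity}, Nonlinearity 17 (2004), 2187--2201.
\bibitem{CFL} X.~Cabr\'e, E.~Fontich, R.~de la Llave, \emph{The parameterization method for invariant manifolds I}, Indiana Univ. Math. J. 52 (2003), 283--328.
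\bibitem{CDGMS} P.-N.~Chen, R.~Donninger, I.~Glogi\'c, M.~McNulty, B.~Sch\"orkhuber, \emph{Co-dimension one stable blowup for the quadratic wave equation beyond the light cone}, arXiv:2209.07905.
\bibitem{CGS} E.~Csobo, I.~Glogi\'c, B.~Sch\"orkhuber, \emph{On blowup for the supercritical quadratic wave equation}, Anal. PDE 17 (2024), no.~2; arXiv:2109.11931.
\bibitem{D} R.~Donninger, \emph{Strichartz estimates in similarity coordinates and stable blowup for the critical wave equation}, Duke Math. J. 166 (2017), 1627--1683.
\bibitem{DS} R.~Donninger, B.~Sch\"orkhuber, \emph{Stable blowup for wave equations in odd space dimensions}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 34 (2017), 1181--1213.
\bibitem{G} I.~Glogi\'c, \emph{Globally stable blowup profile for supercritical wave maps in all dimensions}, Calc. Var. Partial Differential Equations 64 (2025).
\bibitem{GMS} I.~Glogi\'c, M.~Maliborski, B.~Sch\"orkhuber, \emph{Threshold for blowup for the supercritical cubic wave equation}, Nonlinearity 33 (2020), 2143--2158.
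\bibitem{GS} I.~Glogi\'c, B.~Sch\"orkhuber, \emph{Co-dimension one stable blowup for the supercritical cubic wave equation}, Adv. Math. 390 (2021), 107930.
\bibitem{GO} L.~Grafakos, S.~Oh, \emph{The Kato--Ponce inequality}, Comm. Partial Differential Equations 39 (2014), 1128--1157.
\bibitem{KL} I.~Kadar, W.~Li, \emph{Scattering and stability for ODE-type blow-up surfaces for focusing nonlinear wave equations}, arXiv:2602.02715.
\bibitem{KT} M.~Keel, T.~Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998), 955--980.
\bibitem{Ke} J.~B.~Keller, \emph{On solutions of $\Delta u=f(u)$}, Comm. Pure Appl. Math. 10 (1957), 503--510.
\bibitem{Kim} J.~Kim, \emph{Self-similar blow up for energy supercritical semilinear wave equation}, arXiv:2211.13699.
\bibitem{KNS} J.~Krieger, K.~Nakanishi, W.~Schlag, \emph{Center-stable manifold of the ground state in the energy space for the critical wave equation}, Math. Ann. 361 (2015), 1--50.
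\bibitem{Os} R.~Osserman, \emph{On the inequality $\Delta u\ge f(u)$}, Pacific J. Math. 7 (1957), 1641--1647.
\bibitem{O} M.~Ostermann, \emph{Stable blowup for focusing semilinear wave equations in all dimensions}, Trans. Amer. Math. Soc. 377 (2024); arXiv:2304.08187.
\end{thebibliography}

\end{document}
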